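\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage{indentfirst}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\D{\mathbb{D}}
\def\GI{\mathbf{I}}
\def\GS{\mathbf{S}}
\def\Ge{\mathbf{e}}
\def\Gt{\mathbf{t}}
\def\Gn{\mathbf{n}}
\def\Ga{\mathbf{a}}
\def\Gm{\mathbf{m}}
\def\eps{\varepsilon}
\def\cB{\mathcal{B}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cJ{\mathcal{J}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cP{\mathcal{P}}
\def\cT{\mathcal{T}}
\def\cU{\mathcal{U}}
\def\cV{\mathcal{V}}
\def\tA{\mathsf{A}}
\def\tI{\mathsf{I}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sym}{sym}

\begin{document}
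\title{ASYMPTOTIC BEHAVIOR OF THE LIGHTEST STABLE COLUMN.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how much elastic material is needed to carry a small compressive force $P$ over a unit distance without buckling. The setting is three-dimensional nonlinear elasticity and the shape of the body is arbitrary. The least volume is of order $P\ln(1/P)/\ln\ln(1/P)$. The lower bound relies on approximations of the identity built by optimal transport. The upper bound relies on a Korn's type inequality for prisms whose cross section is a hierarchical structure of straight rods.
\end{abstract}

\section{Introduction}

The subject of this paper is the compressive load that a light elastic structure can bear. In \cite{BG}, Blanchard and Griso fix a skeleton, thicken it into rods of radius $\delta$ and let $\delta$ tend to $0$. The volume $V$ is then of order $\delta^2$. Their Korn's type inequality has a constant of order $1/\delta$, and large rotations appear when the total force has order $\delta^4$, that is $V^2$. This is Euler's law. It is far below the force of order $V$ that the same material bears in traction. We ask how much of this gap is due to the choice of a fixed skeleton, and we leave the shape of the body entirely free.

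A column $\Omega$ is a body of unit height placed between two rigid frictionless plates, the upper one being pushed by a force $P$. The total energy is
$$J_P(v)=\int_\Omega W(E(v))+P\,\big(H(v)-1\big),$$
where $E(v)$ is the Green-St Venant's tensor and $H(v)$ is the deformed height. The column carries $P$ if it has an uncollapsed equilibrium, within the elastic range, whose second variation is nonnegative (Definition \ref{carry}). Let $\cV(P)$ be the infimum of the volumes of such columns. Our main result (Theorem \ref{main}) is that, for small $P$,
\begin{equation}\label{law}
c\,P\,\frac{\ln(1/P)}{\ln\ln(1/P)}\;\le\;\cV(P)\;\le\;C\,P\,\frac{\ln(1/P)}{\ln\ln(1/P)},
\end{equation}
with constants that depend only on the material. Thus no frame, shell or foam has a compressive strength proportional to its volume as this volume tends to $0$. On the other hand the loss is less than a logarithm, whereas a solid rod needs a volume of order $P^{1/2}$.

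For the lower bound we show that every set of small measure can be flattened, in some direction at almost every point, by a contraction close to the identity. Composing $n$ such maps, at scales adapted to the body, we find a scale at which the stiffness in the softest direction is at most $C/n$ times the mass. A bending mode at this scale bounds the load. The resulting estimate (Theorem \ref{compression}) applies to arbitrary bodies under dead loads, and not only to columns.

For the upper bound we use a prism, so that uniform compression is an exact solution. Its cross section is a triangular frame of rods of width $\delta$, each rod being filled with smaller frames, and so on. In a plain iteration the ratio of stiffness to mass would lose a fixed factor at each generation. We use instead frames with one heavy side and two light sides, which lose only a factor $1+C\delta^2$. About $\delta^{-2}$ generations are then possible, and the Korn constant does not grow with their number (Theorem \ref{Korn}).

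General accounts of elasticity and of rods are given in \cite{Ant,Cia}. The search for the strongest column goes back to Lagrange. Within beam theory the best taper is studied in \cite{Kel,CO}; it improves only the constant in front of $P^{1/2}$. Hollow columns are compared in \cite{Bud}, and hierarchical materials in \cite{Lak}. The closest earlier works are those of Farr and Mao \cite{FM}, whose space frames with $G$ generations have volume of order $P^{(G+1)/(G+2)}$, and of Farr \cite{Far}, whose fractal strut has volume of order $P\exp\big(2\sqrt{\ln 3\,\ln(1/P)}\big)$. These values come from beam and shell formulas applied generation by generation. We know of no earlier lower bound beyond $cP$ for unrestricted shapes. Light structures of optimal stiffness, with buckling left aside, are treated in \cite{BIR}. The link between buckling loads and Korn constants is due to \cite{GT}, and the distinction between local and global buckling of a composite is analyzed in \cite{GMT}. Our flattening maps are inspired by the width functions of \cite{ACP}, by \cite{DPR}, and by the use of optimal transport in \cite{Ser}. The estimates in rods and junctions follow the pattern of \cite{BG2,BG}.

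The plan is the following. Section 2 describes the geometry. Section 3 constructs the approximations of the identity. Section 4 is devoted to the hierarchical structure and to its Korn's type inequality. The elastic problem is set in Section 5. Section 6 bounds the compression in an arbitrary light body, and \eqref{law} is proved in Section 7. Four auxiliary lemmas are gathered in an appendix.

\section{Geometry and notations.}

We denote by $\GS_d$ the symmetric $d\times d$ matrices, and by $|\cdot|$ the Euclidean norm or the Lebesgue measure. We set $(\nabla u)_{ab}=\partial_bu_a$ and $e(u)=\sym\nabla u$. In the plane, $x^\perp$ is $x$ rotated by $\pi/2$. For small $t>0$,
$$\cL(t)=\frac{\ln(1/t)}{\ln\ln(1/t)}.$$
The constants $c$ and $C$ are absolute, except in Sections 5 and 7 where they may depend on the material.

\subsection{The columns.}

A {\it column} is a bounded Lipschitz open set $\Omega\subset\R^2\times(0,1)$ whose boundary meets the planes $x_3=0$ and $x_3=1$ in sets $\Gamma_0$ and $\Gamma_1$ of positive area. The deformations and their variations belong to the vector space
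$$\D=\big\{v\in W^{1,\infty}(\Omega;\R^3)\;\big|\;v_3=0\text{ on }\Gamma_0,\quad v_3\text{ is constant on }\Gamma_1\big\}.$$
The value of $v_3$ on $\Gamma_1$ is denoted $H(v)$.

\subsection{The tiles.}

Let $\Gt_1,\Gt_2,\Gt_3$ be unit vectors of $\R^2$ with zero sum, and let $T$ be the open triangle with vertices $0$, $\Gt_1$, $\Gt_1+\Gt_2$. Let $\mathcal G$ be the group of the maps $x\mapsto z\pm x$, $z\in\mathbb Z\Gt_1+\mathbb Z\Gt_2$. The images of $T$ under $\mathcal G$ form a tiling $\cT_1$ of the plane, and we set $\cT_\ell=\ell\cT_1$. By a union of triangles we always mean the interior of the union of their closures. A {\it block} is a triangle which is a union of triangles of $\cT_1$.

\begin{definition}
A {\bf tile} is a set $\omega$ obtained by removing from $T$ finitely many (possibly none) pairwise disjoint closed triangles contained in $T$, called holes. We denote by $\omega^\#$ the plane deprived of the images of the holes under $\mathcal G$. The density of $\omega$ is $\rho(\omega)=|\omega|/|T|$.
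\end{definition}

Let $Y$ be a period of $\omega^\#$ made of two adjacent triangles. For $\xi\in\R^2$ and $E\in\GS_2$, the homogenized energies are
$$\mathbb A_\omega(\xi)=\min_\phi\frac1{|Y|}\int_{Y\cap\omega^\#}|\xi+\nabla\phi|^2,\qquad
\mathbb C_\omega(E)=\min_\phi\frac1{|Y|}\int_{Y\cap\omega^\#}|E+e(\phi)|^2,$$
where $\phi$ is a periodic $H^1$ field, scalar in the first case and planar in the second.

\subsection{The rods and the junctions.}

Let $1/s\ge100$ be an integer and let $\delta=2s$. The triangles of $\cT_s$ are called {\it cells}. Let $S_i$ be the union of the cells which touch a line of $\cT_1$ parallel to $\Gt_i$, and let $S=S_1\cup S_2\cup S_3$. Each $S_i$ is a family of parallel strips with area fraction $\delta$. For $i\ne i'$, the set $S_i\cap S_{i'}$ has area fraction $\delta^2$ and lies within distance $2s$ of the vertices of $\cT_1$. The frame $T\cap S$ is a tile with one hole.

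For a vertex $p$ of $\cT_1$, let $\mathcal H_p$ be the hexagon made of the six cells around $p$. Given a block $\cB$, a vertex $p$ and an edge $[p,q]$ of $\cT_1$ in $\overline\cB$, the corresponding {\it junction} and {\it rod} are
$$\cJ_p=\cB\cap\mathcal H_p,\qquad\cP_{pq}=\cB\cap\operatorname{conv}(\mathcal H_p\cup\mathcal H_q).$$
They are convex unions of cells. The rods cover $\cB\cap S$, each point lying in at most six of them. We denote by $\langle\phi\rangle_p$ the value at $p$ of the projection of $\phi$ on the affine functions in $L^2(\cJ_p)$. Then
\begin{equation}\label{node}
\langle\phi\rangle_p=\phi(p)\quad\text{if $\phi$ is affine},\qquad|\langle\phi\rangle_p|^2\le C\fint_{\cJ_p}|\phi|^2.
\end{equation}

Finally, let $G$ be a union of cells, each cell $\Delta$ carrying a tile $\omega_\Delta$. The parameter $\eps$ always has the form $s/m$ with $m$ an integer. We denote by $G_\eps$ the set obtained by removing from each cell $\Delta$ the holes of $\eps\omega_\Delta^\#$. Every $H^1$ field on $G_\eps$ is extended harmonically into these holes (see Lemma \ref{hom}).

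\section{An approximation theorem.}

In a neighborhood of a set of small measure, the identity has many approximations which are almost constant in some direction. In the statement below, the matrix $M_j$ selects the direction and $d_j$ is the local scale.

\begin{theorem}\label{approx}
There is an integer $n_0$ with the following property. Let $n\ge n_0$ and let $Z\subset\R^3$ be a nonempty compact set with $|Z|<(27n^{12})^{-n}$. There exist bounded open sets $Z\subset U_0\subset\dots\subset U_n$, with $d_j=\dist(\cdot,\R^3\setminus U_j)\le1$, and smooth maps $X_{j-1}:U_0\to\R^3$, $M_j:U_j\to\GS_3$ $(1\le j\le n)$, such that
\begin{gather}
0\le M_j\le\GI_3,\qquad\tr M_j\ge1,\qquad|\nabla M_j|\le Cn/d_j\qquad\text{in }U_j,\label{ap1}\\
|X_{j-1}(y)-y|\le Cn^{-4}d_j(y),\qquad|\nabla X_{j-1}(y)|\le C\qquad\text{for }y\in U_0.\label{ap2}
\end{gather}
Moreover the nonnegative functions $q_j=M_j:\big(\nabla X_{j-1}\nabla X_{j-1}^T\big)$ satisfy
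\begin{equation}\label{ap3}
\sum_{j=1}^nq_j\le C\qquad\text{in }U_0.
\end{equation}
\end{theorem}

\begin{proof}
{\it Step 1.} We define the sets $U_j$.

Choose a bounded open set $U_0\supset Z$ with $|U_0|\le(27n^{12})^{-n}$. Let $U_{j+1}$ be the union of the open balls $B$ such that $|U_j\cap B|>n^{-12}|B|$. It is bounded and contains $U_j$. Vitali's covering lemma gives $|U_{j+1}|\le27n^{12}|U_j|$. Hence $|U_n|\le1$ and $d_j\le1$ for $j\le n$.

If $y\in U_{j+1}$ and $R>d_{j+1}(y)$, the ball $B(y,R)$ is not one of these balls. Letting $R$ decrease to $d_{j+1}(y)$ we get
\begin{equation}\label{sparse}
|U_j\cap B(y,d_{j+1}(y))|\le n^{-12}|B(y,d_{j+1}(y))|,\qquad\text{and so}\qquad d_j\le n^{-4}d_{j+1}.
\end{equation}

\noindent{\it Step 2.} We construct $M_j$ satisfying \eqref{ap1}, and a smooth $\Theta_j:U_j\to\R^3$ with
\begin{equation}\label{theta}
|\Theta_j|\le Cn^{-4}d_{j+1},\qquad|\nabla\Theta_j-M_j|\le C/n.
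\end{equation}

Let $(\chi_\alpha,y_\alpha)$ be given by Lemma \ref{whitney} for $U_{j+1}$ and $\tau=1/10$. Apply Lemma \ref{flat} to the set $U_j\cap B(y_\alpha,d_{j+1}(y_\alpha))$. By \eqref{sparse}, it gives a function $\psi_\alpha$ with $|\nabla\psi_\alpha|\le n^{-4}d_{j+1}(y_\alpha)$. We set
$$\Theta=\sum_\alpha\chi_\alpha^2\nabla\psi_\alpha,\qquad M=\sum_\alpha\chi_\alpha^2\nabla^2\psi_\alpha.$$
Almost everywhere in $U_j$ we have $0\le M\le\GI_3$, $\tr M\ge1$, $|\Theta|\le Cn^{-4}d_{j+1}$ and $|\nabla\Theta-M|\le Cn^{-4}$.

Now let $(\widetilde\chi_\beta,\widetilde y_\beta)$ be given by Lemma \ref{whitney} for $U_j$ and $\tau=1/10$, and let $\varrho_\beta$ be a standard mollifier of radius $d_j(\widetilde y_\beta)/n$. We set
$$\Theta_j=\sum_\beta\widetilde\chi_\beta^2\,(\Theta*\varrho_\beta),\qquad M_j=\sum_\beta\widetilde\chi_\beta^2\,(M*\varrho_\beta).$$
Then \eqref{ap1} and the first estimate in \eqref{theta} hold. The second one follows from
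$$\nabla\Theta_j-M_j=\sum_\beta\widetilde\chi_\beta^2\,(\nabla\Theta-M)*\varrho_\beta+\sum_\beta(\Theta*\varrho_\beta-\Theta)\otimes\nabla\widetilde\chi_\beta^2,$$
since $|\nabla\Theta|\le C$.

\noindent{\it Step 3.} We compose these maps.

Set $X_0(y)=y$ and $X_j=X_{j-1}-\Theta_j\circ X_{j-1}$. Suppose that $|X_{j-1}(y)-y|\le C_1n^{-4}d_j(y)$. For $n$ large, $X_{j-1}(y)$ lies in $U_j$, so $X_j(y)$ is defined. By \eqref{sparse} and \eqref{theta},
$$|X_j(y)-y|\le(C_1n^{-4}+2C)\,n^{-4}d_{j+1}(y).$$
With $C_1=3C$, this proves the first estimate in \eqref{ap2} by induction.

Together with \eqref{ap1} and \eqref{theta}, that estimate gives
$$\nabla X_j=\big(\GI_3-M_j(y)+O(1/n)\big)\nabla X_{j-1}.$$
Since $(\GI_3-M_j)^2\le\GI_3-M_j$, we deduce
$$|\nabla X_j|^2+q_j\le(1+C/n)\,|\nabla X_{j-1}|^2.$$
As $j\le n$, the gradients $\nabla X_j$ are bounded by an absolute constant. Summing over $j$ gives \eqref{ap3}.
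\end{proof}

\section{A Korn's type inequality for a hierarchical structure.}

\subsection{Stiff and stable tiles.}

For an open set $O\subset\R^2$, $k>0$ and $(f,g)\in H^1(O)\times H^1(O;\R^2)$ we set
$$\cE_k(f,g;O)=\int_Ok^2f^2+|\nabla f-kg|^2+|e(g)|^2.$$
Up to constants, this is the strain energy per unit length of the displacement $(g\cos kx_3,\,f\sin kx_3)$ of the prism with cross section $O$. We fix
$$K=C_*\,\delta^{-2}.$$
Here $C_*$ is an absolute constant. It is only required to exceed three absolute constants met below, none of which depends on $C_*$.

\begin{definition}
Let $a_1,a_2,a_3>0$. A tile $\omega$ has {\bf stiffness} $(a_1,a_2,a_3)$ if
$$\mathbb C_\omega(E)>\frac12\sum_{i=1}^3a_i\,(E\Gt_i\cdot\Gt_i)^2\qquad\text{for all }E\in\GS_2\setminus\{0\}.$$
It is {\bf stable} if for every block $\cB$ of side $m$, every $k\ge1/m$ and every $(f,g)$,
\begin{equation}\label{stable}
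k^2\int_{\cB\cap\omega^\#}|g|^2\le K\,\cE_k(f,g;\cB\cap\omega^\#).
\end{equation}
\end{definition}

Note that $\frac34|E|^2\le\sum_i(E\Gt_i\cdot\Gt_i)^2\le\frac32|E|^2$. So the solid tile $T$ has stiffness $(1,1,1)$, and it is stable by Lemma \ref{tri} if $C_*$ is large. Rotating a tile by $\pm2\pi/3$ about the center of $T$ permutes its stiffnesses and preserves stability.

Let $\omega$ have stiffness $(a_1,a_2,a_3)$ and set $a_*=\min_ia_i$. The test fields $\phi\Gt_i$ show that $\mathbb A_\omega(\xi)\ge\mathbb C_\omega(\sym(\Gt_i\otimes\xi))$. The zero field shows that $\rho(\omega)\ge\mathbb C_\omega(\Gt_i\otimes\Gt_i)$. Therefore, for each $i$,
\begin{equation}\label{coer}
\begin{gathered}
\mathbb C_\omega(E)\ge c\big(a_i(E\Gt_i\cdot\Gt_i)^2+a_*|E|^2\big),\\
\mathbb A_\omega(\xi)\ge c\big(a_i(\xi\cdot\Gt_i)^2+a_*|\xi|^2\big),\qquad\rho(\omega)\ge a_i/2.
\end{gathered}
\end{equation}

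\subsection{Estimates in a cell.}

\begin{lemma}\label{cell}
Let $\omega$ be a stable tile with $\rho(\omega)\le63\,\delta^{-2}a_*$, and let $\Delta$ be a cell carrying $\omega$. If $\eps$ is small enough, then
$$k^2\int_{\Delta_\eps}|g|^2\le K\,\cE_k(f,g;\Delta_\eps)\qquad\text{for all }k\ge1\text{ and all }(f,g).$$
\end{lemma}

\begin{proof}
For $k\ge1/s$ this is \eqref{stable} for the block $\Delta/\eps$ and the frequency $k\eps$.

Suppose that the inequality fails, along a sequence $\eps\to0$, for some $k_\eps\to k\in[1,1/s]$ and some $(f_\eps,g_\eps)$ with norm $1$ in $L^2(\Delta)$. The energies are bounded. By Lemma \ref{hom} and Korn's inequality on $\Delta$, a subsequence converges weakly in $H^1(\Delta)$ to some $(f,g)\ne0$, and
$$K\cE^0\le\rho k^2\int_\Delta|g|^2,\qquad\text{where}\quad\cE^0=\int_\Delta\rho k^2f^2+\mathbb A_\omega(\nabla f-kg)+\mathbb C_\omega(e(g)).$$
On the other hand, Lemma \ref{tri} with $L=s$ and \eqref{coer} give
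$$\rho k^2\int_\Delta|g|^2\le C\Big(\frac1{k^2s^2}+\frac\rho{a_*}\Big)\cE^0\le C\delta^{-2}\cE^0.$$
If $C_*>C$, we get $\cE^0=0$ and $(f,g)=0$, a contradiction.
\end{proof}

\subsection{Estimates in a rod.}

Let $b_1,b_2,b_3>0$. To each cell $\Delta\subset S$ we assign a stable tile $\omega_\Delta$, in a way invariant under $\mathcal G$. We set $b_\Delta=\max\{b_i\,|\,\Delta\subset S_i\}$. We assume that $\omega_\Delta$ has a stiffness $(a_1,a_2,a_3)$, depending on $\Delta$, such that
\begin{equation}\label{hyp}
\begin{gathered}
a_i\ge b_i\ \text{ whenever }\Delta\subset S_i,\qquad a_*\ge\delta^2b_\Delta,\qquad\rho(\omega_\Delta)\le63\,b_\Delta,\\
\text{and that}\qquad\max_ib_i\le\delta^{-2}\min_ib_i.
\end{gathered}
\end{equation}
Then $\omega_\eps=(T\cap S)_\eps$ is a new tile, and $\omega_\eps^\#=S_\eps$.

Let $\cB$ be a block and let $(f,g)$ be defined on $\cB\cap\omega_\eps^\#$. We set $f_p=\langle f\rangle_p$ and $g_p=\langle g\rangle_p$. To an edge $[p,q]$ with $q-p=\Gt_i$ we associate the rigid displacement
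$$r_{pq}(x)=g_p+\vartheta\,(x-p)^\perp,\qquad\vartheta=(g_q-g_p)\cdot\Gt_i^\perp,$$
and the discrete energy
$$D_{pq}=\big|(g_q-g_p)\cdot\Gt_i\big|^2+\Big|f_q-f_p-\frac k2(g_p+g_q)\cdot\Gt_i\Big|^2+k^2(f_p^2+f_q^2).$$

\begin{lemma}\label{rod}
Assume \eqref{hyp}. If $\eps$ is small enough, then for every block, every rod $\cP=\cP_{pq}$ with $q-p=\Gt_i$, every $k\in(0,1]$ and every $(f,g)$,
\begin{equation}\label{rodest}
b_i\,\delta\,D_{pq}+\delta^2\int_{\cP_\eps}|g-r_{pq}|^2\le C\,\cE_k(f,g;\cP_\eps).
\end{equation}
\end{lemma}

\begin{proof}
Up to lattice translations there are finitely many rods, so we may fix one, with $p=0$. We write $b=b_i$, $\Gt=\Gt_i$, $\Gn=\Gt^\perp$. The indices $t$ and $n$ denote components and derivatives along $\Gt$ and $\Gn$.

\noindent{\it Step 1.} We change the unknowns. Set
$$h=g-r_{pq},\qquad\phi=f-f_p-k\,g_p\cdot x,\qquad\beta=k\vartheta,\qquad\lambda=k\,(f_p+k\,g_p\cdot x).$$
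Then $\lambda$ is affine and
\begin{equation}\label{normal}
\langle\phi\rangle_p=0,\qquad\langle h\rangle_p=0,\qquad\langle h_n\rangle_q=0.
\end{equation}
With $\gamma=\nabla\phi-\beta x^\perp-kh$, the energy $\cE_k(f,g;\cP_\eps)$ is equal to
$$\cF_\eps=\int_{\cP_\eps}|\lambda+k\phi|^2+|\gamma|^2+|e(h)|^2.$$
The left hand side of \eqref{rodest} is at most $C\cN_\eps$, where
$$\cN_\eps=b\delta\Big(\langle h_t\rangle_q^2+\langle\phi\rangle_q^2+\lambda(p)^2+\lambda(q)^2\Big)+\delta^2\int_{\cP_\eps}|h|^2.$$
We shall prove that $\cN_\eps\le C\cF_\eps$ for all $k\in[0,1]$, all $\beta\in\R$, all affine $\lambda$ and all $(\phi,h)$ satisfying \eqref{normal}, now regarded as independent.

\noindent{\it Step 2.} We treat the homogenized rod.

Let $\cN_0$ be $\cN_\eps$ with $\int_\cP\rho|h|^2$ in place of the last integral, and let
$$\cF_0=\int_\cP\rho|\lambda+k\phi|^2+\mathbb A(\gamma)+\mathbb C(e(h)),$$
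where $\rho$, $\mathbb A$, $\mathbb C$ are those of $\omega_\Delta$ in each cell $\Delta$. By \eqref{coer} and \eqref{hyp} we have $\cF_0\ge cb\delta\,\cU^2$, where
$$\cU^2=\fint_\cP|\partial_th_t|^2+\gamma_t^2+\delta^2\big(|e(h)|^2+|\gamma|^2\big)+|\lambda+k\phi|^2.$$

In the variables $(x_t,x_n/\delta)$ the rod is convex, has diameter at most $C$ and contains a disc of radius $c$. Its Poincar\'e, Korn and extension constants are therefore absolute (see \cite{OSY}). Its $H^1$ norm is equivalent to
$$|||\psi|||^2=\fint_\cP\psi^2+|\partial_t\psi|^2+\delta^2|\partial_n\psi|^2.$$
The trace inequality on the lines $x_t=\text{const}$, and \eqref{node}, give
\begin{equation}\label{trace}
|\langle\psi\rangle_p|+|\langle\psi\rangle_q|\le C|||\psi|||.
\end{equation}

Apply Korn's inequality to the field $(h_t,\delta h_n)$ in the rescaled variables. We obtain a rigid displacement $r$ with $|||(h-r)_t|||+\delta|||(h-r)_n|||\le C\cU$. From \eqref{normal} and \eqref{trace} we get $|r_t(p)|+\delta|r_n(p)|+\delta|r_n(q)|\le C\cU$, so that $|||r_t|||+\delta|||r_n|||\le C\cU$. Since $|\partial_nh_n|\le|e(h)|$, we conclude that
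\begin{equation}\label{hest}
|||h_t|||\le C\cU,\qquad\delta^2\fint_\cP\big(|h|^2+|\nabla h|^2\big)\le C\cU^2.
\end{equation}

Choose $\psi\in C_c^\infty(\cP)$ with mean value $1$ and $|\partial_t\psi|+\delta|\partial_n\psi|\le C$. The field $(\nabla\psi)^\perp$ is orthogonal to $\nabla\phi$ in $L^2(\cP)$. Hence $2\beta=\fint_\cP(\gamma+kh)\cdot(\nabla\psi)^\perp$, and \eqref{hest} gives $\delta|\beta|\le C\cU$. Now
$$\partial_t\phi=\gamma_t-\beta x_n+kh_t,\qquad\partial_n\phi=\gamma_n+\beta x_t+kh_n,\qquad|x_n|\le\delta.$$
With \eqref{normal} and \eqref{trace} this yields $|||\phi|||\le C\cU$. Then $\fint_\cP\lambda^2\le C\cU^2$, and so $|\lambda|\le C\cU$ on $\overline\cP$ because $\lambda$ is affine. The first group of terms in $\cN_0$ is thus at most $Cb\delta\,\cU^2$.

It remains to estimate $\int_\cP\rho|h|^2$. Let $\cP'=\cP\cap\big(B(p,2s)\cup B(q,2s)\big)$. By \eqref{hyp}, $\rho\le63\,b$ outside $\cP'$ and $\rho\le63\,\delta^{-2}b$ in $\cP'$. Poincar\'e's inequality on the two convex pieces of $\cP'$, with \eqref{node}, \eqref{normal}, \eqref{trace} and \eqref{hest}, gives
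$$\int_{\cP'}|h|^2\le C\delta^2\Big(\int_\cP|\nabla h|^2+\langle h_t\rangle_q^2\Big)\le C\delta\,\cU^2.$$
Also $\int_\cP|h|^2\le C\delta^{-1}\cU^2$ by \eqref{hest}. Hence $\delta^2\int_\cP\rho|h|^2\le Cb\delta\,\cU^2$.

We have proved that $\cN_0\le C_0\cF_0$ with an absolute constant $C_0$. We have also proved that $\cF_0=0$ only if $(\phi,h,\beta,\lambda)=0$.

\noindent{\it Step 3.} We return to the perforated rod.

Suppose that $\cN_\eps>2C_0\cF_\eps$ along a sequence $\eps\to0$, with the normalization
$$\int_\cP\big(\phi_\eps^2+|h_\eps|^2+\lambda_\eps^2\big)+\beta_\eps^2=1.$$
Then $\cN_\eps$ and $\cF_\eps$ are bounded. By Lemma \ref{hom}, $(\phi_\eps,h_\eps)$ is bounded in $H^1(\cP)$. Along a subsequence $k_\eps$, $\beta_\eps$ and $\lambda_\eps$ converge, and $(\phi_\eps,h_\eps)$ converges weakly. The limit is nonzero and satisfies \eqref{normal}. Lemma \ref{hom} gives $\cN_0\ge2C_0\cF_0$, which contradicts Step 2.
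\end{proof}

\subsection{The construction of a new tile.}

\begin{prop}\label{step}
Assume \eqref{hyp}. For $\eps$ small enough, the tile $\omega_\eps$ is stable and has stiffness $(\delta b_1,\delta b_2,\delta b_3)$.
\end{prop}

\begin{proof}
{\it Step 1.} We prove the bound on the stiffness.

Suppose that it fails, along a sequence $\eps\to0$, for matrices $E_\eps\to E$ of norm $1$. Let $\phi_\eps$ be the periodic minimizers defining $\mathbb C_{\omega_\eps}(E_\eps)$. We extend them harmonically into the small holes, then into the large holes of the frame, and we subtract their mean values. By Lemma \ref{hom} and Korn's inequality for periodic fields, a subsequence converges weakly in $H^1(Y)$ to a periodic field $\phi$.

There are finitely many tiles $\omega_\Delta$, and their stiffness inequalities are strict. So Lemma \ref{hom} and \eqref{hyp} give, for some $\nu>1$,
$$\liminf_{\eps\to0}\mathbb C_{\omega_\eps}(E_\eps)\ge\frac\nu2\sum_{i=1}^3\frac{b_i}{|Y|}\int_{Y\cap S_i}\big((E+e(\phi))\Gt_i\cdot\Gt_i\big)^2.$$
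The set $S_i$ is periodic and invariant under translations along $\Gt_i$. Hence $e(\phi)\Gt_i\cdot\Gt_i$ has zero integral over $Y\cap S_i$. The right hand side is therefore at least $\frac\nu2\sum_i\delta b_i(E\Gt_i\cdot\Gt_i)^2$, a contradiction.

\noindent{\it Step 2.} We prove the stability.

Let $\cB$ be a block of side $m$. If $k\ge1$, we obtain \eqref{stable} by summing Lemma \ref{cell} over the cells; its assumption follows from \eqref{hyp}.

Let now $1/m\le k\le1$, and write $\cE=\cE_k(f,g;\cB\cap\omega_\eps^\#)$. Let $\bar f,\bar g$ be the continuous fields on $\cB$ which are affine on each triangle of $\cT_1$ and take the values $f_p,g_p$ at the vertices.

On such a triangle, $e(\bar g)$ is determined by the three elongations $(g_q-g_p)\cdot\Gt_i$. The affine field $\nabla\bar f-k\bar g$ has symmetric gradient $-k\,e(\bar g)$, and its circulation along $[p,q]$ is $f_q-f_p-\frac k2(g_p+g_q)\cdot\Gt_i$. An affine field is determined by its symmetric gradient and these three circulations. Consequently $\cE_k(\bar f,\bar g;\cB)\le C\sum D_{pq}$, the sum being over the edges in $\overline\cB$. Lemmas \ref{tri} and \ref{rod} then give
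$$\big(\min_ib_i\big)\,\delta\,k^2\int_\cB|\bar g|^2\le C\cE.$$

Each perforated rod has area at most $C\delta\max_ib_i$, and $|r_{pq}|\le C(|g_p|+|g_q|)$ on it. Using \eqref{rodest} again, we get
$$\int_{\cB\cap\omega_\eps^\#}|g|^2\le C\delta^{-2}\cE+C\big(\max_ib_i\big)\,\delta\int_\cB|\bar g|^2.$$
We multiply by $k^2\le1$ and use the last condition in \eqref{hyp}. This proves \eqref{stable} with the constant $C\delta^{-2}$. The constant $C$ is absolute, so $C\delta^{-2}\le K$ if $C_*$ is large.
\end{proof}

\subsection{The hierarchy and the Korn's type inequality.}

\begin{prop}\label{hier}
For each integer $0\le j\le\delta^{-2}/126$ there are stable tiles $\tI_j$ and $\tA_j$ such that
\begin{align*}
&\tI_j\text{ has stiffness }(\delta^j,\delta^j,\delta^j),&&\rho(\tI_j)\le7\delta^j,\\
&\tA_j\text{ has stiffness }(\delta^j,\delta^{j+2},\delta^{j+2}),&&\rho(\tA_j)\le(1+126\,j\delta^2)\,\delta^j\le2\delta^j.
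\end{align*}
\end{prop}

\begin{proof}
We take $\tI_0=\tA_0=T$. Given $\tI_j$ and $\tA_j$, we apply Proposition \ref{step} four times. Condition \eqref{hyp} is immediate in each case.

$\bullet$ Place $\tI_j$ in all the cells of $S$, with $b_i=\delta^j$. We get a tile $\tI_j'$ with the three stiffnesses $\delta^{j+1}$ and density at most $21\delta^{j+1}$.

$\bullet$ Place $\tI_j'$ in all the cells of $S$, with $b_i=\delta^{j+1}$. We get a tile $\tI_j''$ with the three stiffnesses $\delta^{j+2}$ and density at most $63\delta^{j+2}$.

$\bullet$ Place $\tA_j$ in $S_1$ and $\tI''_j$ in the rest of $S$, with $(b_1,b_2,b_3)=(\delta^j,\delta^{j+2},\delta^{j+2})$. We get $\tA_{j+1}$, and
$$\rho(\tA_{j+1})\le\delta\rho(\tA_j)+2\delta\cdot63\delta^{j+2}.$$

$\bullet$ In each cell that lies in only one $S_i$, place $\tA_j$ rotated so that its stiff direction is $\Gt_i$. Place $\tI_j$ in the other cells of $S$, and take $b_i=\delta^j$. We get $\tI_{j+1}$. Since $\delta\le1/50$,
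$$\rho(\tI_{j+1})\le3\delta\cdot2\delta^j+3\delta^2\cdot7\delta^j\le7\delta^{j+1}.\qedhere$$
\end{proof}

\begin{theorem}\label{Korn}
For every small enough $V>0$ there is a planar set $\omega$, which is an equilateral triangle with finitely many triangular holes, such that
$$V\le|\omega|\le4V,\qquad\operatorname{diam}\omega\le C\cL(V)^{-1/4},$$
and such that on the column $\Omega=\omega\times(0,1)$
\begin{equation}\label{korn}
\int_\Omega|\partial_3w|^2\le C\,\cL(V)\int_\Omega|e(w)|^2\qquad\text{for all }w\in\D.
\end{equation}
\end{theorem}

\begin{proof}
{\it Step 1.} We choose the cross section.

Choose $s$ so that $1000\,\cL(V)\le\delta^{-2}\le2000\,\cL(V)$, and let $n$ be the integer part of $\delta^{-2}/126$. For $V$ small we have $n\ge5\cL(V)$ and $\ln(1/\delta)\ge\frac14\ln\ln(1/V)$. Hence $\delta^n\le V$.

A cell carrying $\tI_j$ has area $\sigma_j=s^2|T|\rho(\tI_j)$ after perforation. We have $\sigma_n\le V<\sigma_0$. Let $j\ge1$ be the first index such that $\sigma_j\le V$. By \eqref{coer}, $\rho(\tI_j)\ge\delta^j/2$, and so $\sigma_j\ge\delta\sigma_{j-1}/14\ge\delta V/14$. The least integer $N$ with $N^2\sigma_j\ge V$ satisfies $N^2\sigma_j\le4V$ and $N\le C\delta^{-1/2}$.

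Let $G$ be a triangle made of $N^2$ cells, all carrying $\tI_j$, and let $\omega=G_\eps$. Its area and its diameter are as stated. For $\eps$ small, Lemma \ref{cell} gives
\begin{equation}\label{section}
k^2\int_\omega|g|^2\le K\,\cE_k(f,g;\omega)\qquad\text{for all }k\ge1.
\end{equation}

\noindent{\it Step 2.} We expand $w\in\D$ in Fourier series. With $k$ running over $\pi,2\pi,\dots$,
$$(w_1,w_2)=g_0+\sum_kg_k\cos kx_3,\qquad w_3=H(w)\,x_3+\sum_kf_k\sin kx_3.$$
By orthogonality and \eqref{section},
$$\int_\Omega|e(w)|^2\ge\frac14\sum_k\cE_k(f_k,g_k;\omega)\ge\frac1{4K}\sum_kk^2\int_\omega|g_k|^2=\frac1{2K}\int_\Omega|\partial_3(w_1,w_2)|^2.$$
Finally $|\partial_3w_3|\le|e(w)|$ and $K\le C\cL(V)$.
\end{proof}

\section{Elastic structure.}

The material is homogeneous and has no residual stress. Its elastic range is $\{E\in\GS_3\,|\,|E|\le\theta\}$, where $0<\theta\le1/4$ is fixed. We assume that the energy $W$ is of class $C^2$ in a neighborhood of this set, and that on this set
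\begin{equation}\label{HypW}
W(0)=0,\qquad W(E)\ge c|E|^2,\qquad W(Q^TEQ)=W(E)\quad\text{for all }Q\in O(3).
\end{equation}
Isotropy is used only in Lemma \ref{uniform}. The St Venant-Kirchhoff's material satisfies these assumptions.

Let $\Omega$ be a column and $P\ge0$. For $v\in\D$ with $E(v)=\frac12(\nabla v^T\nabla v-\GI_3)$ in the elastic range, we set
$$J_P(v)=\int_\Omega W(E(v))+P\,\big(H(v)-1\big).$$
Writing $E=E(v)$, the first and second variations in the direction $u\in\D$ are
\begin{align}
J_P'(v)[u]&=\int_\Omega W'(E):(\nabla v^T\nabla u)+P\,H(u),\label{var1}\\
J_P''(v)[u,u]&=\int_\Omega W''(E)\big[\sym(\nabla v^T\nabla u)\big]^2+W'(E):(\nabla u^T\nabla u).\label{var2}
\end{align}

\begin{definition}\label{carry}
The column $\Omega$ {\bf carries} the force $P$ if there is $v\in\D$ such that

$\bullet$ $|E(v)|\le\theta$ and $\det\nabla v>0$ almost everywhere,

$\bullet$ $H(v)\ge1/2$ and $J_P(v)\le0$,

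$\bullet$ $J'_P(v)[u]=0$ and $J''_P(v)[u,u]\ge0$ for all $u\in\D$.

\noindent We denote by $\cV(P)$ the infimum of $|\Omega|$ over the columns that carry $P$.
\end{definition}

The condition on $H(v)$ excludes collapsed and hanging states. The condition $J_P(v)\le0$ says that the stored energy does not exceed the work of the load. It holds along any smooth branch of equilibria that starts from the identity and on which $H\le1$, because $dJ_P/dP=H-1$ on such a branch. The two conditions together give
\begin{equation}\label{energy}
\int_\Omega W(E(v))\le P/2.
\end{equation}

\begin{lemma}\label{uniform}
There are $c_1,c_2>0$ with the following property. Let $\Omega=\omega\times(0,1)$ be a column such that $\int_\Omega|\partial_3w|^2\le K_0\int_\Omega|e(w)|^2$ on $\D$, with $K_0\ge1$. Then $\Omega$ carries every $P\le c_1|\omega|/K_0$. The corresponding equilibrium is $v(x)=Dx$, with $D$ a diagonal matrix, and
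\begin{equation}\label{strict}
J_P''(v)[u,u]\ge c_2\int_\Omega|e(Du)|^2\qquad\text{for all }u\in\D.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{HypW}, $W'(0)=0$ and $W''(0)$ is positive definite. For small $p\ge0$ the equation $W'(E)=-p\,\Ge_3\otimes\Ge_3$ therefore has a unique small solution $E$. By isotropy, $E$ is diagonal and $E_{11}=E_{22}$. Let $D=(\GI_3+2E)^{1/2}$. For some $\kappa>0$ we have
$$D_{33}=1-\kappa p+o(p),\qquad W(E)=\tfrac12\kappa p^2+o(p^2).$$
If $c_1$ is small, we can choose $p\le2P/|\omega|$ so that $P=pD_{33}|\omega|$. Then $v(x)=Dx$ belongs to $\D$ and \eqref{var1} vanishes. Moreover $J_P(v)=-|\omega|\big(\frac12\kappa p^2+o(p^2)\big)\le0$, and the other pointwise conditions are clear.

For $u\in\D$, the field $w=Du$ is in $\D$ and $\sym(\nabla v^T\nabla u)=e(w)$. So \eqref{var2} gives
$$J''_P(v)[u,u]\ge c\int_\Omega|e(w)|^2-2p\int_\Omega|\partial_3w|^2\ge(c-4c_1)\int_\Omega|e(w)|^2.\qedhere$$
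\end{proof}

\section{The compression carried by a light body.}

The next theorem involves no constitutive law. In it, $v$ is a deformation, $\Pi$ is the opposite of the Kirchhoff stress and $f$ is a dead load. The open set $O$ is a region of space free of supports and surface loads. Under an integral over $\Omega$, every function of $y\in\R^3$ is evaluated at $y=v(x)$.

\begin{theorem}\label{compression}
There are absolute constants $V_0$ and $C$ with the following property. Let $\Omega\subset\R^3$ be a bounded open set of volume $V\le V_0$, and let $v:\overline\Omega\to\R^3$ be continuous, with $|v(\overline\Omega)|\le2V$. Let $O\subset\R^3$ be open, $\Pi\in L^2(\Omega;\GS_3)$, $f\in L^1(\Omega;\R^3)$ and $\Lambda>0$. Assume that for all $\phi\in C_c^\infty(O;\R^3)$,
\begin{gather}
\int_\Omega\Pi:\nabla\phi+\int_\Omega f\cdot\phi=0,\label{equil}\\
\int_\Omega\Pi:(\nabla\phi^T\nabla\phi)\le\Lambda\int_\Omega|e(\phi)|^2.\label{stab}
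\end{gather}
Then for every unit vector $\Ga$ and every $\zeta\in C_c^\infty(O)$ with $|\zeta|\le1$ and $|\nabla\zeta|\le1$,
\begin{equation}\label{compr}
\int_\Omega\zeta^2\,\Pi\Ga\cdot\Ga\le C\bigg(\frac{\Lambda V+\|f\|_{L^1}}{\cL(V)}+\|\Pi\|_{L^2}\sqrt{\frac V{\cL(V)}}\;\bigg).
\end{equation}
\end{theorem}

\begin{proof}
{\it Step 1.} We select a scale.

Let $n$ be the integer part of $\cL(V)/20$. For $V_0$ small we have $n\ge n_0$ and
$$n\ln(27n^{12})\le13\,n\ln n\le\tfrac{13}{20}\ln(1/V).$$
So Theorem \ref{approx} applies to $Z=v(\overline\Omega)$. By \eqref{ap3} there is an index $j$ such that the function $\kappa=(q_j+1/n)^{1/2}$ satisfies
\begin{equation}\label{kappa}
\int_\Omega\kappa^2\le CV/n.
\end{equation}

Let $(\chi_\alpha,y_\alpha,B_\alpha)$ be given by Lemma \ref{whitney} for $U_j$ and $\tau=n^{-2}$. Finitely many balls $B_\alpha$ meet $Z$. We fix one of them and set
$$d=d_j(y_\alpha)\le1,\qquad\chi=\zeta\chi_\alpha,\qquad\overline\Pi_\alpha=\int_\Omega\chi^2\Pi,$$
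$$R_\alpha=\int_{\Omega\cap v^{-1}(B_\alpha)}\Lambda\kappa^2+|\Pi|\kappa+|f|/n.$$
Note that $|\nabla\chi|\le Cn^2/d$.

Let $\xi$ be a unit eigenvector of $M_j(y_\alpha)$ for its largest eigenvalue. By \eqref{ap1},
$$M_j\ge\tfrac13\,\xi\otimes\xi-\frac Cn\,\GI_3\qquad\text{in }B_\alpha.$$
We set $\eta=\xi\cdot X_{j-1}$ and $w=\xi\cdot y-\eta$. Since $\nabla\eta=\nabla X_{j-1}^T\xi$, we get from \eqref{ap2}, in $B_\alpha\cap U_0$,
\begin{equation}\label{corr}
|w|\le Cn^{-4}d,\qquad\nabla w=\xi-\nabla\eta,\qquad|\nabla\eta|\le C\kappa,\qquad|\nabla\eta|\le C.
\end{equation}
The test fields below are smooth in $U_0$. They become admissible after multiplication by a function of $C_c^\infty(U_0)$ equal to $1$ near $Z$, and this changes none of the integrals.

\noindent{\it Step 2.} We show that the soft direction $\xi$ transmits little force.

Take $\phi=\chi^2w\,\mathbf c$ in \eqref{equil}, where $\mathbf c$ is an arbitrary unit vector. By \eqref{corr}, on $B_\alpha\cap Z$ we have $|\phi|\le C/n$ and
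$$\nabla\phi=\chi^2\,\mathbf c\otimes\xi+O(\kappa).$$
Hence
\begin{equation}\label{soft}
|\overline\Pi_\alpha\xi|\le CR_\alpha.
\end{equation}

\noindent{\it Step 3.} We test the stability with a bending mode.

Let $\Gm$ be a unit vector orthogonal to $\xi$ and let $\ell=n^{-3}d$. Consider the complex field
$$u=\chi\,e^{i\,\Gm\cdot y/\ell}\,\big(\ell\,\xi-i\,w\,\Gm\big).$$
Both $|w|/\ell$ and $\ell|\nabla\chi|$ are at most $C/n$. So, on $B_\alpha\cap Z$,
$$\nabla u=i\chi\,e^{i\,\Gm\cdot y/\ell}\,G+O(1/n),\qquad G=\xi\otimes\Gm-\Gm\otimes\nabla w.$$
By \eqref{corr},
$$\sym G=\sym(\Gm\otimes\nabla\eta)=O(\kappa),$$
$$G^TG=\Gm\otimes\Gm+\nabla w\otimes\nabla w=\Gm\otimes\Gm+\xi\otimes\xi+O(\kappa).$$
We apply \eqref{stab} to the real part and to the imaginary part of $u$, and we add the two inequalities. The oscillating factors cancel, and we obtain
\begin{equation}\label{bend}
\overline\Pi_\alpha\Gm\cdot\Gm+\overline\Pi_\alpha\xi\cdot\xi\le CR_\alpha.
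\end{equation}

\noindent{\it Step 4.} Choose $\Gm$ so that $\Ga$ lies in the plane spanned by $\xi$ and $\Gm$. Then \eqref{soft} and \eqref{bend} give $\overline\Pi_\alpha\Ga\cdot\Ga\le CR_\alpha$. We sum over $\alpha$. Since $\sum_\alpha\chi_\alpha^2=1$ on $Z$ and the balls have bounded overlap,
$$\int_\Omega\zeta^2\,\Pi\Ga\cdot\Ga\le C\int_\Omega\Lambda\kappa^2+|\Pi|\kappa+|f|/n.$$
The Cauchy-Schwarz inequality and \eqref{kappa} give \eqref{compr}.
\end{proof}

\begin{remark}
Consider a sequence of bodies satisfying the assumptions of Theorem \ref{compression}, with $V\to0$, with $O$ and $\Lambda$ fixed, and with $\Pi$ and $f$ uniformly bounded. The right hand side of \eqref{compr} is $o(V)$. So every weak limit of the stress measures $v_\#(-\Pi\,dx)/V$ is positive semidefinite in $O$. At a fixed level of strain, light stable bodies can only converge to systems in pure tension. In particular they cannot converge to a truss with a compressed member.
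\end{remark}

\section{Asymptotic behavior of $\cV(P)$.}

We can now prove the law announced in the introduction.

\begin{theorem}\label{main}
Assume \eqref{HypW}. There are positive constants $c$, $C$ and $P_0$, depending only on $W$ and $\theta$, such that
$$c\,P\,\cL(P)\le\cV(P)\le C\,P\,\cL(P)\qquad\text{for }0<P\le P_0.$$
The upper bound is achieved by a prism whose cross section is connected and has diameter at most $C\cL(P)^{-1/4}$. This prism carries every force in $[0,P]$ by a uniform compression which satisfies \eqref{strict}.
\end{theorem}

\begin{proof}
{\it Step 1.} We prove the lower bound.

Let $\Omega$ be a column of volume $V$ which carries $P$, and let $v$ be as in Definition \ref{carry}. If $V\ge P^{1/2}$, there is nothing to prove. We therefore assume $V<P^{1/2}$, so that $V\le V_0$ and $\cL(V)\ge\cL(P)/2$ for $P_0$ small.

The map $v$ is Lipschitz on $\overline\Omega$ and $\det\nabla v\le(3/2)^{3/2}<2$. Hence $|v(\overline\Omega)|\le2V$. Set
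$$\Pi=-\nabla v\,W'(E(v))\,\nabla v^T,\qquad O=\R^2\times(0,1/2).$$
In the elastic range, $|\Pi|^2\le C|E(v)|^2\le CW(E(v))$. So \eqref{energy} gives $\|\Pi\|_{L^2}^2\le CP$.

If $\phi\in C_c^\infty(O;\R^3)$, then $u=\phi\circ v$ vanishes on $\Gamma_0$, and also on $\Gamma_1$ because $H(v)\ge1/2$. We have $\nabla u=\nabla\phi\,\nabla v$ and $\sym(\nabla v^T\nabla u)=\nabla v^Te(\phi)\nabla v$. So \eqref{var1} gives \eqref{equil} with $f=0$, and \eqref{var2} gives \eqref{stab} with $\Lambda=C$.

Fix a nonzero $\zeta_0\in C_c^\infty(0,1/2)$ with $|\zeta_0|\le1/2$ and $|\zeta_0'|\le1/2$. The choice $u=\big(\int_0^{v_3}\zeta_0^2\big)\Ge_3$ in \eqref{var1} gives
$$\int_\Omega\zeta_0(v_3)^2\,\Pi_{33}=P\int_0^{1/2}\zeta_0^2.$$
We apply Theorem \ref{compression} with $\Ga=\Ge_3$, taking for $\zeta$ the product of $\zeta_0(y_3)$ and a horizontal cut-off equal to $1$ on $v(\overline\Omega)$. We obtain
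$$P\le C\bigg(\frac V{\cL(V)}+\sqrt{\frac{PV}{\cL(V)}}\;\bigg).$$
Hence $P\le CV/\cL(V)\le CV/\cL(P)$.

\noindent{\it Step 2.} We prove the upper bound.

Apply Theorem \ref{Korn} with $V=C_1P\cL(P)$, where $C_1$ is a constant. For $P$ small we have $\cL(P)/2\le\cL(V)\le\cL(P)$. The prism obtained has volume between $V$ and $4V$. By Lemma \ref{uniform} it carries every force up to $cV/\cL(V)\ge cC_1P$. It remains to take $C_1=1/c$.
\end{proof}

\begin{remark}
The test fields of Step 1 vanish near the plates, except the vertical one that measures the force. The lower bound therefore holds also for clamped ends. Both bounds hold in the linearized theory of buckling as well. In that theory the deformation is the identity, stability is \eqref{stab}, and \eqref{energy} is replaced by a bound $\|\Pi\|_{L^2}^2\le CP$ on the compliance.
\end{remark}

\begin{remark}
The constant in \eqref{korn} has the best possible order among all prisms of volume $V$. Indeed, suppose that a prism satisfies \eqref{korn} with some constant $K_0$. Then Theorem \ref{compression} applies with $v(x)=x$, $\Pi=\Ge_3\otimes\Ge_3/K_0$, $f=0$ and $\Lambda=1$, and it gives $K_0\ge c\,\cL(V)$.
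\end{remark}

\begin{remark}
Stability is understood here as stability under small perturbations of the perfect structure. We make no claim about global minimizers or about the sensitivity to imperfections. The successive scales in Proposition \ref{hier} are chosen by compactness and are not estimated.
\end{remark}

\section{Appendix}

The first two lemmas were used in Sections 3 and 6, and the last two in Section 4.

For the first one we recall a theorem of Brenier and McCann \cite{Bre,McC} (see also \cite[Theorems 2.12 and 4.8]{Vil}). Let $A\subset\R^3$ be a bounded set of positive measure, and let $B$ be the ball of the same measure centered at the origin. There is a convex function $\psi_0$ on $\R^3$ whose gradient takes its values in $\overline B$ and whose pointwise Hessian satisfies $\det\nabla^2\psi_0=1$ almost everywhere in $A$. We truncate this Hessian by means of a convex envelope, in the manner of \cite{LL}.

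\begin{lemma}\label{flat}
Let $A\subset\R^3$ be bounded and measurable, with $|A|\le|B(0,\lambda)|$. There is a function $\psi\in C^{1,1}(\R^3)$ such that
$$|\nabla\psi|\le\lambda,\qquad0\le\nabla^2\psi\le\GI_3,\qquad\Delta\psi\ge1\ \text{ a.e. in }A.$$
\end{lemma}

\begin{proof}
We may assume $|A|>0$. The function $\psi_0$ above is $\lambda$-Lipschitz. Let $\Phi=\frac12|y|^2-\psi_0$, let $\Psi$ be the convex envelope of $\Phi$, and set $\psi=\frac12|y|^2-\Psi$. For all $y,h\in\R^3$,
$$\tfrac12\big(\Phi(y+h)+\Phi(y-h)\big)-\tfrac12|h|^2\le\Phi(y),$$
$$\Phi(y+h)-h\cdot y-\tfrac12|h|^2-\lambda|h|\le\Phi(y).$$
If we replace $\Phi$ by $\Psi$ in the left hand sides, they become convex functions of $y$ which lie below $\Phi$. They therefore lie below $\Psi$. This gives $0\le\nabla^2\Psi\le\GI_3$ and $|\nabla\psi|\le\lambda$.

At almost every $y\in A$, both $\Phi$ and $\Psi$ have a second order expansion and $\det\nabla^2\psi_0(y)=1$. If $\Psi(y)=\Phi(y)$, then $\nabla^2\psi(y)\ge\nabla^2\psi_0(y)$, and so $\Delta\psi(y)\ge3$.

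If $\Psi(y)<\Phi(y)$, we claim that $\nabla^2\Psi(y)$ is singular. Otherwise, let $l$ be the tangent affine function of $\Psi$ at $y$. For small $t>0$ the set $\{\Psi<l+t\}$ is a small neighborhood of $y$, on which $l+t<\Phi$. Then $\max(\Psi,l+t)$ is a convex minorant of $\Phi$ which exceeds $\Psi$ at $y$, and this is impossible. So $\nabla^2\psi(y)$ has the eigenvalue $1$, and $\Delta\psi(y)\ge1$.
\end{proof}

\begin{lemma}\label{whitney}
Let $U\subset\R^3$ be bounded and open, $d=\dist(\cdot,\R^3\setminus U)$ and $0<\tau\le1/10$. There are balls $B_\alpha=B(y_\alpha,\tau d(y_\alpha))$, locally finite in $U$ and with overlap at most $C$, and functions $\chi_\alpha\in C_c^\infty(B_\alpha)$, such that
$$\sum_\alpha\chi_\alpha^2=1\ \text{ in }U,\qquad|\nabla\chi_\alpha|\le\frac C{\tau d(y_\alpha)}.$$
\end{lemma}

\begin{proof}
This is Whitney's construction. Take a maximal family of points $y_\alpha\in U$ for which the balls $\frac1{10}B_\alpha$ are disjoint. Since $d$ is $1$-Lipschitz, two balls $B_\alpha$ that meet have comparable radii. This bounds the overlap. By maximality the balls $\frac12B_\alpha$ cover $U$. Take cut-off functions $\varphi_\alpha\in C_c^\infty(B_\alpha)$ equal to $1$ on $\frac12B_\alpha$, and set $\chi_\alpha=\varphi_\alpha(\sum_\beta\varphi_\beta^2)^{-1/2}$.
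\end{proof}

\begin{lemma}\label{tri}
On an equilateral triangle $\Delta$ of side $L$, for all $k>0$ and all $(f,g)$,
$$k^2\int_\Delta|g|^2\le C\int_\Delta L^{-2}f^2+|\nabla f-kg|^2+k^2L^2|e(g)|^2.$$
If $kL\ge1$, then $k^2\int_\Delta|g|^2\le C\cE_k(f,g;\Delta)$.
\end{lemma}

\begin{proof}
By scaling we may take $L=1$ in the first inequality. Korn's inequality gives a rigid displacement $r$ with $\|g-r\|_{L^2}\le C\|e(g)\|_{L^2}$. Fix a nonzero function $\psi\ge0$ in $C_c^\infty(\Delta)$. Then
$$k\int_\Delta\psi|r|^2=k\int_\Delta\psi\,(r-g)\cdot r-\int_\Delta\psi\,(\nabla f-kg)\cdot r-\int_\Delta f\operatorname{div}(\psi r).$$
All norms on rigid displacements are equivalent, and the first inequality follows. For the second one, cut $\Delta$ into equal triangles whose side lies in $[1/k,2/k]$.
\end{proof}

The last lemma collects standard facts on perforated domains \cite{OSY}.

\begin{lemma}\label{hom}
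Let $G$ be a finite union of cells carrying tiles. Let $\rho$, $\mathbb A$ and $\mathbb C$ be those of $\omega_\Delta$ in each cell $\Delta$.

(i) The harmonic extension into the holes reproduces affine fields, and
$$\|\nabla f\|_{L^2(G)}\le C'\|\nabla f\|_{L^2(G_\eps)},\qquad\|e(g)\|_{L^2(G)}\le C'\|e(g)\|_{L^2(G_\eps)},$$
where $C'$ depends on the tiles but not on $\eps$.

(ii) If $f_\eps\rightharpoonup f$ and $g_\eps\rightharpoonup g$ weakly in $H^1(G)$, and $z_\eps\to z$ strongly in $L^2(G)$, then
\begin{gather*}
\lim_{\eps\to0}\int_{G_\eps}|z_\eps|^2=\int_G\rho|z|^2,\qquad\liminf_{\eps\to0}\int_{G_\eps}|e(g_\eps)|^2\ge\int_G\mathbb C(e(g)),\\
\liminf_{\eps\to0}\int_{G_\eps}|\nabla f_\eps-z_\eps|^2\ge\int_G\mathbb A(\nabla f-z).
\end{gather*}
\end{lemma}

\begin{proof}
(i) A tile $\omega$ is a connected Lipschitz domain, and the harmonic extension is bounded from $H^1(\omega)$ to $H^1(T)$. Subtracting a constant or a rigid displacement, and using Poincar\'e's or Korn's inequality on $\omega$, we get the two estimates on $T$. They are invariant under scaling, and we sum them over the triangles of $\cT_\eps$.

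(ii) We argue in one cell $\Delta$. The characteristic function of $\eps\omega^\#$ converges weakly-$*$ to $\rho$, which gives the first limit. By the two-scale compactness theorem \cite{All} (or by unfolding \cite{CDG}), along a subsequence $\nabla f_\eps$ two-scale converges to $\nabla f(x)+\nabla_y\widehat f(x,y)$, with $\widehat f$ periodic in $y$. The restriction of $\nabla f_\eps-z_\eps$ to $\eps\omega^\#$ then two-scale converges to the restriction of $\nabla f-z+\nabla_y\widehat f$ to $\Delta\times\omega^\#$. The lower semicontinuity of the $L^2$ norm and the definition of $\mathbb A$ give the last inequality. The argument for $e(g_\eps)$ is the same.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACP} G. Alberti, M. Cs\"ornyei, D. Preiss, Differentiability of Lipschitz functions, structure of null sets, and other problems. Proceedings of the International Congress of Mathematicians (Hyderabad, 2010), Vol. III, 1379--1394.

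\bibitem{All} G. Allaire, Homogenization and two-scale convergence. SIAM J. Math. Anal. 23 (1992), 1482--1518.

\bibitem{Ant} S.S. Antman, Nonlinear Problems of Elasticity. Springer, New York (1995).

\bibitem{BIR} J.-F. Babadjian, F. Iurlano, F. Rindler, Shape optimization of light structures and the vanishing mass conjecture. Duke Math. J. 172 (2023), 43--103.

\bibitem{BG2} D. Blanchard, G. Griso, Decomposition of deformations of thin rods. Application to nonlinear elasticity. Anal. Appl. 7 (2009), 21--71.

\bibitem{BG} D. Blanchard, G. Griso, Asymptotic behavior of structures made of straight rods. arXiv:1010.3614 (2010).

\bibitem{Bre} Y. Brenier, Polar factorization and monotone rearrangement of vector-valued functions. Comm. Pure Appl. Math. 44 (1991), 375--417.

\bibitem{Bud} B. Budiansky, On the minimum weights of compression structures. Int. J. Solids Struct. 36 (1999), 3677--3708.

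\bibitem{Cia} P.G. Ciarlet, Mathematical Elasticity, Vol. I. North-Holland, Amsterdam (1988).

\bibitem{CDG} D. Cioranescu, A. Damlamian, G. Griso, The periodic unfolding method in homogenization. SIAM J. Math. Anal. 40 (2008), 1585--1620.

\bibitem{CO} S.J. Cox, M.L. Overton, On the optimal design of columns against buckling. SIAM J. Math. Anal. 23 (1992), 287--325.

\bibitem{DPR} G. De Philippis, F. Rindler, On the structure of $\mathcal A$-free measures and applications. Ann. of Math. 184 (2016), 1017--1039.

\bibitem{Far} R.S. Farr, Fractal design for an efficient shell strut under gentle compressive loading. Phys. Rev. E 76 (2007), 056608.

\bibitem{FM} R.S. Farr, Y. Mao, Fractal space frames and metamaterials for high mechanical efficiency. EPL 84 (2008), 14001.

\bibitem{GMT} G. Geymonat, S. M\"uller, N. Triantafyllidis, Homogenization of nonlinearly elastic materials, microscopic bifurcation and macroscopic loss of rank-one convexity. Arch. Rational Mech. Anal. 122 (1993), 231--290.

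\bibitem{GT} Y. Grabovsky, L. Truskinovsky, The flip side of buckling. Contin. Mech. Thermodyn. 19 (2007), 211--243.

\bibitem{Kel} J.B. Keller, The shape of the strongest column. Arch. Rational Mech. Anal. 5 (1960), 275--285.

\bibitem{Lak} R. Lakes, Materials with structural hierarchy. Nature 361 (1993), 511--515.

\bibitem{LL} J.-M. Lasry, P.-L. Lions, A remark on regularization in Hilbert spaces. Israel J. Math. 55 (1986), 257--266.

\bibitem{McC} R.J. McCann, A convexity principle for interacting gases. Adv. Math. 128 (1997), 153--179.

\bibitem{OSY} O.A. Oleinik, A.S. Shamaev, G.A. Yosifian, Mathematical Problems in Elasticity and Homogenization. North-Holland, Amsterdam (1992).

\bibitem{Ser} D. Serre, Divergence-free positive symmetric tensors and fluid dynamics. Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018), 1209--1234.

\bibitem{Vil} C. Villani, Topics in Optimal Transportation. American Mathematical Society, Providence (2003).

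\end{thebibliography}

\end{document}
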